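\documentclass[12pt,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\D}{\mathcal D}
\newcommand{\Lin}{\mathcal L}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title{\bf Compactness and blow-up for positone and semipositone $p$-Laplacian problems with critical growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove sharp a priori estimates for all positive solutions of the Brezis--Nirenberg problem for the $p$-Laplacian, for every $1<p<N$ and every smooth bounded domain, without any assumption on the energy. Solutions can blow up only at finitely many interior points, with one bubble at each, and we obtain the Brezis--Peletier laws for their locations and heights. In particular, the solution set is compact when $N\ge p^2$. In slightly higher dimensions the results also hold for the semipositone problem. Finally, we show that Druet's positive mass characterization of the existence of minimizers is false for the $p$-Laplacian when $2<p<N<p^2-p+1$.
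\end{abstract}

\section{Introduction}

Consider the Dirichlet problem
\begin{equation}\label{P}
\left\{\begin{aligned}
-\Delta_p u&=\lambda u^{p-1}+u^{p^*-1-\eps}-\mu&&\text{in }\Omega\\
u&>0&&\text{in }\Omega\\
u&=0&&\text{on }\partial\Omega
\end{aligned}\right.
\end{equation}
in a smooth bounded domain $\Omega\subset\R^N$, with $1<p<N$, $p^*=Np/(N-p)$, and $\lambda,\eps,\mu\ge0$. For $\eps=\mu=0$ this is the problem of Brezis and Nirenberg \cite{BN}. It is solvable if $N\ge p^2$ and $\lambda$ lies between $0$ and the first eigenvalue $\lambda_1$ (see Guedda and V\'eron \cite{GV}). Perera et al.\ \cite{PSS} showed that it remains solvable for small $\mu>0$. Their key step is a uniform H\"older estimate for the gradients of solutions whose energy is less than that of one bubble. Here we ask what happens at all energy levels.

For $p=2$ and $\mu=0$ there is a well-developed answer. Han \cite{Han} and Rey \cite{Rey} proved the conjectures of Brezis and Peletier \cite{BP} on the place and rate of blow-up, and solutions with several bubbles are also understood (see Bahri et al.\ \cite{BLR}, Li \cite{Li}, and K\"onig and Laurain \cite{KL}). That theory uses the Green representation formula and, near the boundary, the Kelvin transform. Neither is available when $p\ne2$. In that case Knaap and Peletier \cite{KP} treated radial solutions, Garc\'ia Azorero and Peral \cite{GP} proved concentration of least energy solutions, and Cao et al.\ \cite{CPY} proved compactness for possibly sign-changing solutions of bounded energy when $N>p^2+p$. Recently Zhang \cite{Z} classified the positive entire solutions of the critical equation and proved an interior Harnack inequality of Schoen type (see also Qin and Zhang \cite{QZ} and Le \cite{Le}). We use this classification to develop the global theory for problem \eqref{P}.

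Fix $\Lambda>0$ and let $\theta=(p^*-1)/(p^*-p)$. We call $(\lambda,\eps,\mu)$ \emph{admissible} if
\[
0\le\lambda\le\Lambda,\qquad 0\le\eps<p^*-p,\qquad 0\le\mu\le\Lambda\lambda^\theta,
\]
and $\mu=0$ unless
\begin{equation}\label{dim}
Np\,(N-p^2)>(N-p)^2.
\end{equation}
Thus there is no restriction on the dimension when $\mu=0$. Condition \eqref{dim} holds if $N\ge p^2+p$, and for $p=2$ it means $N\ge5$. We write $\|u\|^p=\int_\Omega|\nabla u|^p\,dx$ and $d(x)=\dist(x,\partial\Omega)$.

\begin{theorem}\label{T1}
There is a constant $C=C(\Omega,p,\Lambda)$ such that every solution of \eqref{P} with admissible parameters and $\eps\le1/C$ satisfies
\[
\|u\|\le C,\qquad u\le C\ \text{ in }\{d<1/C\},\qquad \eps\,\|u\|_\infty^{p/(p-1)}\le C,
\]
and
\[
\lambda\,\|u\|_\infty^{\frac{p\,(N-p^2)}{(p-1)(N-p)}}\le C\ \text{ if }N>p^2,\qquad
\lambda\log\|u\|_\infty\le C\ \text{ if }N=p^2.
\]
\end{theorem}

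In particular, if $N\ge p^2$ and $\lambda\in(0,\lambda_1)$, the set of all positive solutions of the Brezis--Nirenberg problem is compact in $C^1(\overline\Omega)$. If \eqref{dim} holds, all positive solutions of the semipositone problem in \cite{PSS} are uniformly bounded in $C^{1,\sigma}(\overline\Omega)$, for some $\sigma\in(0,1)$, as $(\lambda,\mu)$ ranges over a compact subset of $(0,\infty)\times[0,\infty)$.

To describe blow-up, let $S$ be the best Sobolev constant and put
\[
\beta=\frac{N-p}{p-1},\qquad \Gamma_z(x)=|x-z|^{-\beta},\qquad\Gamma=\Gamma_0,\qquad\kappa=\beta^{p-1}|\mathbb S^{N-1}|,
\]
\[
U(x)=\big(1+\gamma|x|^{p/(p-1)}\big)^{-(N-p)/p},\qquad\gamma=\beta^{-1}N^{-1/(p-1)},\qquad A=\gamma^{-(N-p)/p}.
\]
Then $-\Delta_pU=U^{p^*-1}$, $U\le A\Gamma$, $U/\Gamma\to A$ at infinity, $\int U^{p^*}=S^{N/p}$, and $\int U^{p^*-1}=\kappa A^{p-1}$. We say that a nonnegative solution of
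\begin{equation}\label{G}
-\Delta_pG=\lambda G^{p-1}
\end{equation}
in a punctured neighborhood of $z$ has a \emph{pole of strength} $a>0$ at $z$ if, near $z$, $G\le C\Gamma_z$ and $-\Delta_pG-\lambda G^{p-1}$ is $\kappa a^{p-1}$ times the Dirac measure at $z$. We then write $G=a\,(\Gamma_z+H)$. If $\lambda=0$ or $N<p^2$, the regular part $H$ is continuous at $z$ (see Lemma \ref{L1}), and $H(z)$ is called the \emph{mass} of the pole.

\begin{theorem}\label{T2}
Let $u_j$ solve \eqref{P} with admissible $(\lambda_j,\eps_j,\mu_j)$, where $\eps_j\to0$ and $\|u_j\|_\infty\to\infty$. Then, along a subsequence, $\lambda_j\to\lambda$, with $\lambda=0$ if $N\ge p^2$, and there are distinct points $z_1,\dots,z_k\in\Omega$ and local maximum points $z_{ij}\to z_i$ of $u_j$ such that the following hold with $M_{ij}=u_j(z_{ij})\to\infty$ and $\delta_{ij}=M_{ij}^{-p/(N-p)}$.
\begin{enumerate}
\item $\|u_j\|^p\to kS^{N/p}$ and $u_j(x)\le C\sum_iM_{ij}\,U\big((x-z_{ij})/\delta_{ij}\big)$ in $\Omega$.
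\item $A^{-1}M_{1j}^{1/(p-1)}u_j$ converges in $C^1_{\rm loc}(\overline\Omega\setminus\{z_1,\dots,z_k\})$ to a positive solution $G$ of \eqref{G}, which has a pole of strength $a_i=\lim\,(M_{1j}/M_{ij})^{1/(p-1)}$ at each $z_i$. If $\lambda=0$, the regular parts satisfy $\nabla H_i(z_i)=0$.
\item For each $i$,
\begin{equation}\label{rate}
\lambda_j\,\Phi(\delta_{ij})+\frac{NS^{N/p}}{(p^*)^2}\,\eps_j\,\delta_{ij}^{-\beta}\to-\frac{N-p}{p}\,\kappa A^pH_i(z_i),
\end{equation}
where $\Phi(\delta)=\delta^{p-\beta}\int_{\R^N}U^p$ if $N>p^2$, $\Phi(\delta)=A^p|\mathbb S^{N-1}|\,|\log\delta|$ if $N=p^2$, and $\Phi=0$ if $N<p^2$.
\end{enumerate}
\end{theorem}

For $p=2$ and $k=1$, parts (ii) and (iii) are the Brezis--Peletier laws. When $k=1$ and $\lambda=0$, the mass is negative by the comparison principle. Least energy solutions therefore show that the rates in Theorem \ref{T1} are optimal.

In the low dimensions $N<p^2$, Theorem \ref{T2} says that blow-up with $\eps_j=0$ requires poles of mass zero. This bears on the minimization problem
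\[
S_\lambda=\inf\Big\{\int_\Omega\big(|\nabla u|^p-\lambda|u|^p\big)\,dx:\ u\in W^{1,p}_0(\Omega),\ \|u\|_{p^*}=1\Big\}.
\]
Let $\lambda_*=\inf\{\lambda:S_\lambda<S\}$. By a \emph{Green function} we mean a positive solution of \eqref{G} in $\Omega\setminus\{y\}$ that vanishes on $\partial\Omega$ and has a pole of strength $1$ at $y$. For $p=2$ and $N=3$, Druet \cite{D} answered a question of Brezis \cite{B} by proving that, for $\lambda<\lambda_1$, three statements are equivalent: $S_\lambda$ is attained; $S_\lambda<S$; some Green function has positive mass. For $2\le p<N<2p$, Angeloni and Esposito \cite{AE1,AE2} constructed Green functions, proved that a positive mass implies $S_\lambda<S$, and obtained a conditional converse. It turns out that both of Druet's equivalences fail for the $p$-Laplacian.

\begin{theorem}\label{T3}
Let $2<p<N<p^2-p+1$. There are a smooth bounded domain $\Omega$ and $\lambda_0\in(\lambda_*,\lambda_1)$ such that
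\begin{enumerate}
\item every Green function with $0\le\lambda\le\lambda_0$ has negative mass, although $S_{\lambda_0}<S$;
\item $S_{\lambda_*}$ is attained, although $S_{\lambda_*}=S$.
\end{enumerate}
\end{theorem}

For $N=3$ this covers every $p\in(2,3)$, so Druet's theorem breaks down as soon as $p$ exceeds $2$.

The proofs proceed as follows. In the interior we follow Schoen's method of isolated blow-up points (see \cite{Li}), in which a Pohozaev identity fixes the sign of the mass. Related neck arguments for the $p$-Laplacian appear in \cite{QZ,Z}. The main difficulty is at the boundary, where an unbounded number of bubbles could accumulate. We first bound $\int_{\partial\Omega}|\nabla u|^p$ by testing the stress tensor against a vector field that is constant on every bubble. This leaves one scenario, a possibly infinite configuration of poles in equilibrium in a half-space, which we exclude by reflecting at the lowest pole. The reflection method meets two familiar obstacles: comparison in an unbounded strip (see Farina et al.\ \cite{FMS}), and local symmetry, which cannot be ruled out by unique continuation (see Damascelli and Pacella \cite{DP}). We overcome the first by iterating over level sets and the second by a flux argument.

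Theorem \ref{T3} comes from the degeneracy of the operator. When $p>2$, a rapidly oscillating potential lowers the energy much more at the flat top of a bubble than on the slope of a Green function. We then turn the potential into a domain by perforation, as in Cioranescu and Murat \cite{CM}.

\begin{remark}
We do not know whether \eqref{dim} is necessary when $\mu>0$, nor whether Druet's equivalences hold for $p\ne2$ in the part of the range $p<N<p^2$ not covered by Theorem \ref{T3}.
\end{remark}

\section{Preliminaries}

Weak solutions of \eqref{P} are bounded \cite{GV}. We use freely the interior and boundary $C^{1,\sigma}$ estimates (see Lieberman \cite{Lb}), the weak comparison principle, and the strong maximum principle and Hopf lemma (see V\'azquez \cite{Va}). Positive solutions of \eqref{G} are analytic where their gradient does not vanish.

If $v\ge0$ and $|\Delta_pv|\le Kv^{p-1}+\mu$ in $B_2$, then the Harnack inequality reads
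\begin{equation}\label{Har}
\sup_{B_1}v\le C(N,p,K)\,\big(\inf_{B_1}v+\mu^{1/(p-1)}\big)
\end{equation}
(see Trudinger \cite{Tr}). If such a function vanishes on a smooth portion of the boundary, interior bounds extend locally up to that portion. Indeed, Harnack chains give $v\le Cd^{-C}$, so a small power of $v$ is integrable, and the local maximum principle applies to the extension of $v$ by zero. We refer to this as the Carleson estimate.

We need the following classification result of Zhang \cite[Theorem 1.1]{Z} (see also \cite{Le}).

\begin{theorem}\label{class}
For $1<p<N$, every positive locally bounded weak solution of $-\Delta_pv=v^{p^*-1}$ in $\R^N$ equals $\delta^{-(N-p)/p}\,U((x-y)/\delta)$ for some $\delta>0$ and $y\in\R^N$.
\end{theorem}

For sequences of bounded energy, and hence for Theorem \ref{T3}, the finite energy case due to V\'etois \cite{Ve} and Sciunzi \cite{Sc} suffices.

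Let $v\in C^1$ solve $-\Delta_pv=f(v)$ and let $F(t)=\int_0^tf$. The stress tensor
\[
T=|\nabla v|^{p-2}\,\nabla v\otimes\nabla v-\Big(\frac{|\nabla v|^p}{p}-F(v)\Big)I
\]
is divergence free (see Degiovanni et al.\ \cite{DMS}). With $\nu$ the outer normal, set
\[
P(v,r)=\int_{\partial B_r}\Big(Tx+\frac{N-p}{p}\,v\,|\nabla v|^{p-2}\nabla v\Big)\cdot\nu.
\]
Write $q=p^*-\eps$. If $v$ solves the equation in \eqref{P} near $\overline B_r$, then $\int_{\partial B_r}T\nu=0$ and
\begin{equation}\label{Poh}
P(v,r)=\int_{B_r}\Big(\lambda v^p+\frac{N\eps}{qp^*}\,v^q-\Big(N-\frac N{p^*}\Big)\mu v\Big)\,dx.
\end{equation}
The next lemma evaluates these boundary integrals at a pole. For related expansions see \cite{AB,AE1,KV,Le}.

\begin{lemma}\label{L1}
Let $\lambda\ge0$, with $\lambda=0$ if $N\ge p^2$, and let $G=\Gamma+H$ be a solution of \eqref{G} with a pole of strength $1$ at $0$. Then $H$ is continuous at $0$, $|x|\,|\nabla H|\to0$, and
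\begin{equation}\label{mass}
\lim_{r\to0}P(G,r)=-\frac{N-p}{p}\,\kappa H(0).
\end{equation}
If $\lambda=0$, then also $\nabla H=\nabla H(0)+O(|x|^\sigma)$ for some $\sigma>0$, and for small $r$
\begin{equation}\label{force}
\int_{\partial B_r}T\nu=-\frac{N+p-2}{N}\,\kappa\,\nabla H(0).
\end{equation}
\end{lemma}

\begin{proof}
Any limit $G_0$ of $r^\beta G(r\,\cdot)$ as $r\to0$ is $p$-harmonic in $\R^N\setminus\{0\}$, is at most $C\Gamma$, and has a pole of strength $1$. By Kichenassamy and V\'eron \cite[Theorem 1.1]{KV}, $G_0-\Gamma$ is bounded near $0$. Comparison with $(1\pm\eta)\Gamma\pm\eta$ gives $G_0=\Gamma$. Since $\nabla\Gamma\ne0$, it follows that $r^\beta G(r\,\cdot)\to\Gamma$ smoothly away from $0$.

In a small ball $B_{r_0}$, compare $G$ from below with $(1-\eta)\Gamma-r_0^{-\beta}$ and from above with the radial function $W$ given by
\[
-W'(r)=\beta r^{-\beta-1}(1+\eta+C\lambda r^p)^{1/(p-1)},\qquad W(r_0)=\max_{\partial B_{r_0}}G.
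\]
Here $-\Delta_pW\ge\lambda G^{p-1}$ for large $C$. Since $\lambda=0$ or $\beta<p$, letting $\eta\to0$ shows that $H$ is bounded.

Write the equation as
\begin{equation}\label{nondiv}
\Delta G+(p-2)\,\frac{D^2G\,\nabla G\cdot\nabla G}{|\nabla G|^2}=-\lambda G^{p-1}|\nabla G|^{2-p}.
\end{equation}
With $r=|x|$, the linearization of the left side at $\Gamma$ is $r^{-2}\Lin$, where
\[
\Lin=(p-1)\,r\partial_r\,(r\partial_r+\beta)+\Delta_{\mathbb S^{N-1}}.
\]
Put $[H]=r|\nabla H|+r^2|D^2H|$. Subtracting the equations for $G$ and $\Gamma$ and applying Schauder estimates on annuli, we get
\begin{equation}\label{boot}
[H]\le C\Big(\operatorname*{osc}_{B_{2r}\setminus B_{r/2}}H+\lambda r^{p-\beta}\Big),\qquad|\Lin H|\le C\big(r^\beta[H]^2+\lambda r^{p-\beta}\big).
\end{equation}
On spherical harmonics of degree $l$, the indicial roots $s$ of $\Lin$ solve $(p-1)\,s\,(s+\beta)=l\,(l+N-2)$. The nonnegative ones are $0<1<s_2<\cdots$. By separation of variables, a bounded $H$ with $\Lin H=O(r^s)$ equals $h+O(r^s)$ if $0<s<1$, and $h+b\cdot x+O(r^s)$ if $1<s<s_2$, and these expansions can be differentiated once. One application of \eqref{boot} gives the first assertions. If $\lambda=0$, then \eqref{boot} turns $H-h=O(r^s)$ into $\Lin H=O(r^{\beta+2s})$, so finitely many steps give the second expansion.

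A direct calculation gives $P(\Gamma+h,r)=-(N-p)\kappa h/p$ when $F=0$. The remaining terms in $P(G,r)$ are $O(\sup_{\partial B_r}(|H-h|+r|\nabla H|)+\lambda r^{p-\beta})$, which proves \eqref{mass}. If $\lambda=0$, then on $\partial B_r$
\[
T\nu=\frac{p-1}{p}\,|\nabla\Gamma|^p\,\nu-|\nabla\Gamma|^{p-1}\big(b+(p-2)(b\cdot\nu)\,\nu+o(1)\big).
\]
Its integral is independent of $r$, and \eqref{force} follows.
\end{proof}

\begin{lemma}\label{L2}
Let $\Sigma\subset\R^N$ be locally finite and let $G>0$ be $p$-harmonic in $\R^N\setminus\Sigma$, with a pole at each point of $\Sigma$. If $0$ is a pole of strength $1$ and nonpositive mass, then $G=\Gamma$ and $\Sigma=\{0\}$.
\end{lemma}

\begin{proof}
Comparison with $(1-\eta)\Gamma-\eta$ gives $G\ge\Gamma$. At a contact point $\nabla G=\nabla\Gamma\ne0$, so the contact set is open and closed in $\R^N\setminus\Sigma$ by the linear strong maximum principle. If it is empty, then $G\ge\Gamma+c$ on a small sphere about $0$ for some $c>0$. By comparison this also holds inside the sphere, so the mass is positive, a contradiction.
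\end{proof}

The following lemma will take the place of the Kelvin transform. Write $x=(x',x_N)$ and $\R^N_+=\{x_N>0\}$.

\begin{lemma}\label{L3}
Let $\Sigma\subset\{x_N\ge1\}$ contain $e_N$, and let its points have mutual distances at least $c_0>0$. Let $G>0$ be $p$-harmonic in $\R^N_+\setminus\Sigma$, vanish continuously on $\partial\R^N_+$, and have a pole of nonpositive mass at each point of $\Sigma$. Then the regular part $H$ at $e_N$ satisfies $\nabla H(e_N)\ne0$.
\end{lemma}

\begin{proof}
\emph{Step 1: size estimates.} Let $m(x')=G(x',1/2)$ and $r_0=\min\{c_0,1\}/8$, and let $a_z$ be the strength of the pole $z$. By the Harnack, Carleson and gradient estimates, $G(x)$ is comparable to $m(x')$ where $1/4\le x_N\le4$ and $\dist(x,\Sigma)\ge r_0/2$, and
\begin{equation}\label{size1}
G+|\nabla G|\le C_r\,m(x')\quad\text{if }0<x_N\le2,\ \dist(x,\Sigma)\ge r.
\end{equation}
For $z\in\Sigma$ with $z_N\le3$, comparison gives
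\[
\min_{\partial B_{r_0}(z)}G\le G-a_z(\Gamma_z-r_0^{-\beta})\le\max_{\partial B_{r_0}(z)}G\quad\text{in }B_{r_0}(z).
\]
Use the left inequality at $z$, where the mass is nonpositive, and on $\partial B_{r_0/2}(z)$. This gives, uniformly in $z$,
\begin{equation}\label{size2}
c\,m(z')\le a_z\le C\,m(z'),\qquad|G-a_z\Gamma_z|\le Ca_z\ \text{ in }B_{r_0}(z).
\end{equation}
It also gives $G\ge c\,m(x')$ for $1\le x_N\le2$. By \eqref{size2} and rescaled $C^{1,\sigma}$ estimates, there is $r_1\le r_0/2$, independent of $z$, such that $|\nabla G|$ is comparable to $a_z|\nabla\Gamma_z|$ in $B_{2r_1}(z)$.

Next let $\iota(x)=\inf_{B_{x_N/4}(x)}G$. Comparison with a radial $p$-harmonic function in $B_{x_N}(x)\setminus B_{x_N/4}(x)$ shows that $\iota(y)\ge c\,\iota(x)$ if $|y-x|\le x_N/4$. One can go from $(x',1/2)$ to $(0,1/2)$ in $O(\log(2+|x'|))$ such steps, so $m$ has at most polynomial growth.

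\emph{Step 2: comparison in the strip.} Let $x^*=(x',2-x_N)$ and $G^*(x)=G(x^*)$. We claim that $G\le G^*$ in $\{0<x_N<1\}$. Fix $1<t_0<t_1$. For $t\in[t_0,t_1]$, let $D_t$ be the part of the strip where $G>tG^*$, and let $E_t\subset\R^{N-1}$ be its projection.

For $x$ in the strip we have $|x-z|\ge|x^*-z|$ for all $z\in\Sigma$. So if $|x^*-z|<r\le r_0$, then \eqref{size1} and \eqref{size2} give $G(x)\le G^*(x)+Ca_z$ and $G^*(x)\ge a_z(r^{-\beta}-C)$. Hence there is $r=r(t_0)>0$ such that $x$ and $x^*$ are at distance at least $r$ from $\Sigma$ for all $x\in D_t$. Thus \eqref{size1} applies to both $G$ and $G^*$ on $D_t$, and $\overline{D_t}$ does not meet the boundary of the strip.

Let $\phi=(G-tG^*)_+$, and let $\eta(x')$ be a cutoff that equals $1$ for $|x'|\le R$ and $0$ for $|x'|\ge2R$. Test the equations for $G$ and $tG^*$ with $\phi\eta$ and subtract. With $s=\max\{p,2\}$, the usual monotonicity inequality and \eqref{size1} give
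\[
\int_{D_t\cap\{|x'|<R\}}m^{p-s}\,|\nabla\phi|^s\,dx\le\frac CR\,\Theta(t,2R),\qquad\Theta(t,R):=\int_{E_t\cap\{|x'|<R\}}m^p\,dx'.
\]
If $x'\in E_{t+\tau}$, then $\phi(x',\cdot)$ rises from $0$ to at least $c\tau m(x')$. Therefore
\[
\Theta(t+\tau,R)\le C\tau^{-s}R^{-1}\,\Theta(t,2R).
\]
Iterating $n$ times with $\tau=(t_1-t_0)/n$ yields $\Theta(t_1,R)\le C_nR^{-n}\,\Theta(t_0,2^nR)$. For large $n$ the right side tends to $0$ as $R\to\infty$, by the polynomial growth of $m$. So the open set $E_{t_1}$ is empty. Since $t_1>1$ is arbitrary, the claim follows.

\emph{Step 3: $G$ is not symmetric near $e_N$.} Suppose $G=G^*$ near $e_N$. Let $O$ be the component of $\{x\in\R^N_+\setminus\Sigma:\nabla G\ne0\}$ containing $B_{2r_1}(e_N)\setminus\{e_N\}$. The set of points of $O$ near which $G^*$ is defined and equals $G$ is open. It is also closed in $O$. Indeed, at a limit point $x\in O$ we have $0<G(x)<\infty$, so $x^*\in\R^N_+\setminus\Sigma$; then $\nabla G^*(x)=\nabla G(x)\ne0$, and both functions are analytic near $x$. Thus $G=G^*$ on $O$, and consequently $\overline O\subset\{0<x_N<2\}$.

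On $O$ put $g=|\nabla G|$, $n=\nabla G/g$, and $\mathsf A=g^{p-2}(I+(p-2)\,n\otimes n)$. The symmetry of $D^2G$ gives $\nabla g=(\partial_ng)\,n+g\,\partial_nn$, and the equation gives $(p-1)\,\partial_ng=-g\dv n$. Hence $|\nabla g|\le Cg|\nabla n|$. Multiplying $\dv(\mathsf A\nabla(gn_i))=0$ by $n_i$ and summing, we obtain the Bochner--Kato inequality
\[
\dv(\mathsf A\nabla g)=g\sum_i\mathsf A\nabla n_i\cdot\nabla n_i\ge c\,g^{p-3}|\nabla g|^2.
\]
Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Let $\zeta$ be Lipschitz, compactly supported, and zero near $\Sigma':=\Sigma\cap\overline O$. Since $g=0$ on $\partial O\setminus\Sigma$, we may test the inequality on $O$ with $\zeta^2\chi(g/\delta)$. The term containing $\chi'$ has a favorable sign, and letting $\delta\to0$ gives
\begin{equation}\label{Cac}
\int_Og^{p-3}|\nabla g|^2\zeta^2\,dx\le C\int_Og^{p-1}|\nabla\zeta|^2\,dx.
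\end{equation}
The Poincar\'e inequality in the slab $\{0<x_N<2\}$, applied to $g^{(p-1)/2}\zeta\,1_O$, now shows that $\int_Og^{p-1}\zeta^2\le C\int_Og^{p-1}|\nabla\zeta|^2$. By polynomial growth this extends to exponentially decaying $\zeta$. Take $\zeta=e^{-\tau|x|/2}\,\xi$, where $\xi$ is a cutoff equal to $0$ on the balls $B_{r_1}(z)$ and to $1$ outside the balls $B_{2r_1}(z)$, $z\in\Sigma'$. For all small $\tau>0$ we get
\begin{equation}\label{flux1}
\int_Og^{p-1}e^{-\tau|x|}\,dx\le C\sum_{z\in\Sigma'}a_z^{p-1}e^{-\tau|z|}<\infty,
\end{equation}
with $C$ independent of $\tau$.

On the other hand, let $X=g^{p-2}\,\nabla G\,1_O$. Away from $\Sigma'$ we have $|\dv(\chi(g/\delta)X)|\le Cg^{p-2}|\nabla g|\,1_{O\cap\{g<2\delta\}}$, which tends to $0$ in $L^1_{\rm loc}$ by \eqref{Cac}. So $-\dv X$ consists only of the point masses $\kappa a_z^{p-1}$ at $z\in\Sigma'$. Testing with $e^{-\tau|x|}$ gives
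\[
\kappa\sum_{z\in\Sigma'}a_z^{p-1}e^{-\tau|z|}\le\tau\int_Og^{p-1}e^{-\tau|x|}\,dx.
\]
Since $e_N\in\Sigma'$, this contradicts \eqref{flux1} for small $\tau$.

\emph{Step 4: a Hopf lemma at the pole.} Let $r=|x-e_N|$, $\omega=(1-x_N)/r$, and $W=G^*-G$. By \eqref{nondiv}, $\widetilde\Lin W=0$ near $e_N$, where $\widetilde\Lin$ is a linear operator satisfying
\[
|\widetilde\Lin\psi-\Lin\psi|\le o(1)\big(r|\nabla\psi|+r^2|D^2\psi|\big)\quad\text{as }r\to0.
\]
The function $W$ is odd under the reflection. By Steps 2 and 3 and the strong maximum principle, $W>0$ in a small lower half-ball centered at $e_N$.

Suppose $\nabla H(e_N)=0$. Then $W=O(r^{1+\sigma})$ by Lemma \ref{L1}. Fix $s\in(1,1+\sigma)$. We have $\Lin(r^s\omega)=c_1r^s\omega$ with $c_1>0$, and $\Lin(r^s\omega^2)\ge r^s(2-2N\omega^2)$. So
\[
\psi=r^s\Big(\omega+\frac{c_1}{2N}\,\omega^2\Big)\quad\text{satisfies}\quad\Lin\psi\ge\frac{c_1}N\,r^s\ \text{ where }\omega\ge0.
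\]
Hence $\widetilde\Lin\psi>0$ in a smaller half-ball. By the Hopf lemma on the flat boundary, $W\ge c\psi$ on the curved boundary of that half-ball. Both functions vanish on its flat boundary and tend to $0$ at $e_N$, so $W\ge c\psi$ inside. This contradicts $W=O(r^{1+\sigma})$.
\end{proof}

\section{Proofs of Theorems \ref{T1} and \ref{T2}}

Throughout this section the parameters are admissible, $\eps_j\to0$, and we pass to subsequences without renaming them. Put $q_j=p^*-\eps_j$ and $\alpha_j=p/(q_j-p)\ge(N-p)/p$. For $\rho\le1$, the rescaling
\begin{equation}\label{scale}
v(x)=\rho^{\alpha_j}u(y+\rho x)
\end{equation}
replaces $(\lambda,\mu)$ by $(\rho^p\lambda,\rho^{\alpha_j(q_j-1)}\mu)$. It preserves admissibility because $\alpha_j(q_j-1)\ge p\theta$. Note that $\beta(p^*-1)>N$ and that \eqref{dim} is equivalent to $\beta\theta>N$.

We begin with a single blow-up point.

\begin{lemma}\label{L4}
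Let $v_j>0$ solve the equation in \eqref{P} in $B_{r_0}$, with $\lambda_j\to\lambda$. Assume that $M_j=v_j(0)=\max v_j\to\infty$ and $|x|^{\alpha_j}v_j\le C$. Put $\delta_j=M_j^{-1/\alpha_j}$ and $m_j=AM_j\delta_j^\beta$. Then:
\begin{enumerate}
\item $v_j(\delta_j\,\cdot)/M_j\to U$ locally uniformly, and $v_j\le CM_jU(\cdot/\delta_j)$ in $B_{r_0/2}$;
\item $m_j\to0$, $\mu_j=o(m_j^{p-1})$, $\delta_jM_j^{p/(N-p)}\to1$, and $\lambda=0$ if $N\ge p^2$;
\item $v_j/m_j$ converges in $C^1_{\rm loc}(B_{r_0}\setminus\{0\})$ to a solution $G=\Gamma+H$ of \eqref{G} with a pole of strength $1$ at $0$;
\item \eqref{rate} holds with $\delta_j$ and $H(0)$, so $H(0)\le0$; moreover, $\nabla H(0)=0$ if $\lambda=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $U_j=v_j(\delta_j\,\cdot)/M_j$ solves the equation in the ball of radius $R_j=r_0/\delta_j$, with parameters $\tilde\lambda_j=\lambda_j\delta_j^p$ and $\tilde\mu_j\le\Lambda\tilde\lambda_j^\theta$. By Theorem \ref{class}, $U_j\to U$ in $C^1_{\rm loc}$. Let $r_j\le R_j/2$ be the largest radius such that
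\[
U_j\le2U\ \text{ in }B_{r_j}\qquad\text{and}\qquad\tilde\mu_jr_j^N\le1.
\]
Then $r_j\to\infty$. For any $s_j\to\infty$ with $s_j=O(r_j)$, the function $G_j=A^{-1}s_j^\beta\,U_j(s_j\,\cdot)$ solves
\[
-\Delta_pG_j=s_j^p\big(\tilde\lambda_j+U_j(s_jx)^{q_j-p}\big)\,G_j^{p-1}-A^{1-p}\tilde\mu_js_j^N\quad\text{in }B_{R_j/s_j}.
\]
The coefficient of $G_j^{p-1}$ is at most $C(1+|x|^{-p})$, and $G_j\le2\Gamma$ in $B_{r_j/s_j}$. By \eqref{Har}, $G_j$ is locally bounded in $C^{1,\sigma}$ away from $0$.

Taking $s_j=r_j$, we see that $P(U_j,r_j)=O(r_j^{-\beta})$. Since $\theta>1$, for $2\le s\le r_j$ we have
\begin{equation}\label{muterm}
\tilde\mu_j\int_{B_s}U_j\le C\tilde\mu_j\,(s^{N-\beta}+\log s)\le C\tilde\mu_js^{N-\beta}+o(\tilde\lambda_j),
\end{equation}
where we used $\log s\le|\log\tilde\mu_j|$ if $\tilde\mu_j>0$. So \eqref{Poh} gives $\tilde\lambda_j\le Cr_j^{-\beta}$. Either $\tilde\mu_j=0$ or $\beta\theta>N$, and in both cases
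\begin{equation}\label{musmall}
\tilde\mu_jr_j^N\to0.
\end{equation}
In particular, the right side of \eqref{muterm} is $o(s^{-\beta})$.

Return to a general $s_j$. By dominated convergence, $A^{1-p}\int_{B_{ts_j}}U_j^{q_j-1}\to\kappa$ for small $t>0$. Hence $G_j$ converges to a solution $G$ of \eqref{G}, with $\lim\tilde\lambda_js_j^p$ in place of $\lambda$, that has a pole of strength $1$ at $0$. By \eqref{Poh}, for small $t$,
\begin{equation}\label{Plim}
s_j^\beta\int_{B_{ts_j}}\Big(\tilde\lambda_jU_j^p+\frac{N\eps_j}{q_jp^*}\,U_j^{q_j}\Big)\to A^pP(G,t).
\end{equation}
If $s_j=o(R_j)$, then $G$ is $p$-harmonic in $\R^N\setminus\{0\}$. Its mass is nonpositive by \eqref{Plim} and \eqref{mass}, so $G=\Gamma$ by Lemma \ref{L2}.

If $r_j=o(R_j)$, then \eqref{musmall} forces $U_j=2U$ somewhere on $\partial B_{r_j}$, which is incompatible with $G=\Gamma$ for $s_j=r_j$. Thus $r_j\ge cR_j$, and (i) follows from \eqref{Har}. We have also shown that
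\begin{equation}\label{neck}
U_j/U\to1\ \text{ uniformly in }B_{s_j}\text{ whenever }s_j=o(R_j).
\end{equation}

Now take $s_j=1/\delta_j$, so that $G_j=v_j/m_j$. This proves (iii), and \eqref{musmall} says that $\mu_j=o(m_j^{p-1})$. Also $m_j\to0$, because $\beta>(N-p)/p$. By \eqref{Plim}, $\eps_j\le C\delta_j^\beta$, so $\delta_jM_j^{p/(N-p)}\to1$.

The first term in \eqref{Plim} equals $A^p\lambda_j\int_{B_t}G_j^p$. If $N\ge p^2$, it is $(1+o(1))\,\lambda_j\Phi(\delta_j)$, by dominated convergence when $N>p^2$ and by (i) and \eqref{neck} when $N=p^2$. Since $\Phi(\delta_j)\to\infty$, we get $\lambda=0$. If $N<p^2$, the term is $O(t^{p-\beta})$. The second term is $(1+o(1))\,N(p^*)^{-2}S^{N/p}\eps_j\delta_j^{-\beta}$. Letting $t\to0$ and using \eqref{mass} proves \eqref{rate}. Finally, the identity $\int_{\partial B_t}T\nu=0$ passes to $G$, so $\nabla H(0)=0$ by \eqref{force} if $\lambda=0$.
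\end{proof}

Now let $u_j$ solve \eqref{P} and put $w_j=u_j^{1/\alpha_j}$. Fix $L>2\sup|x|\,U(x)^{p/(N-p)}$. We select points of $\Omega$ one after another. At each stage we take a point where $w_j$ is largest among all $x$ whose distance to $\partial\Omega$ and to the points already selected is at least $L/w_j(x)$. The process stops, since $w_j$ is bounded, and the selected values of $w_j$ do not increase. It produces a finite, possibly empty, set $\Sigma_j$ such that
\begin{gather}
w_j(x)\,\dist(x,\Sigma_j\cup\partial\Omega)\le L\quad\text{for }x\in\Omega,\label{sel1}\\
w_j(z)\,\ell_j(z)\ge L\quad\text{for }z\in\Sigma_j,\label{sel2}
\end{gather}
where $\ell_j(z)=\dist(z,\partial\Omega\cup(\Sigma_j\setminus\{z\}))$. Both properties are invariant under \eqref{scale}.

\begin{lemma}\label{L5}
Let $v_j$ be rescalings \eqref{scale} of $u_j$ whose domains converge to $D$, where $D$ is $\R^N$, a half-space, or $\Omega$. Suppose that in each bounded set the rescaled points of $\Sigma_j$ stay away from each other and from the boundary, and let $\Sigma\subset D$ be their limit set. Then one of the following holds:
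\begin{enumerate}
\item $v_j$ is locally bounded in $D$;
\item $\Sigma\ne\emptyset$, Lemma \ref{L4} applies at local maximum points converging to each point of $\Sigma$, and the corresponding numbers $m_j$ are comparable. For any one of them, $v_j/m_j$ converges in $C^1_{\rm loc}(D\setminus\Sigma)$ to a positive solution of \eqref{G} with a pole at every point of $\Sigma$.
\end{enumerate}
Here $\lambda$ in \eqref{G} is the limit of the rescaled parameters.
\end{lemma}

\begin{proof}
We keep the notation $w_j,\Sigma_j,\mu_j$ for the rescaled objects. By \eqref{sel1}, $v_j$ is locally bounded in $D\setminus\Sigma$. Suppose it is unbounded near $z=\lim z_j$, $z_j\in\Sigma_j$. Let $y_j$ maximize $v_j$ on a small closed ball about $z$. Then $|y_j-z_j|\le L/w_j(y_j)\to0$, and hence $|x-y_j|\,w_j(x)\le2L$ in the ball. So Lemma \ref{L4} applies at $y_j$.

Since $\mu_j=o(m_j^{p-1})$ and $D\setminus\Sigma$ is connected, \eqref{Har} extends the convergence of $v_j/m_j$ to $D\setminus\Sigma$. The limit is positive by the strong maximum principle. If $v_j$ were bounded near another point of $\Sigma$, then \eqref{Har} would give $v_j\le Cm_j\to0$ there, contrary to \eqref{sel2}. So Lemma \ref{L4} applies at every point of $\Sigma$. The normalizations are comparable because each gives a positive finite limit.
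\end{proof}

Next we show that bubbles do not cluster in the interior.

\begin{lemma}\label{L6}
There is $c_0\in(0,1]$ such that $\ell_j(z)\ge c_0\,d(z)$ for all $j$ and $z\in\Sigma_j$.
\end{lemma}

\begin{proof}
Let $z_j$ minimize $\ell_j/d$ on $\Sigma_j$, and suppose that the minimum tends to $0$. Rescale about $z_j$ with $\rho=\ell_j(z_j)\to0$. By minimality, in each bounded set the rescaled points have mutual distances at least $1-o(1)$. So Lemma \ref{L5} applies with $D=\R^N$ and $\lambda=0$, and $\Sigma$ contains $0$ and a unit vector $e$.

Case (ii) contradicts Lemma \ref{L2}. In case (i), $v_j$ converges to an entire solution $v$ with $v^{p/(N-p)}\ge L$ at both $0$ and $e$, by \eqref{sel2}. By Theorem \ref{class}, $v$ is a bubble. One of these two points is at distance at least $1/2$ from its center, contrary to the choice of $L$.
\end{proof}

This separation gives a boundary estimate even though we do not yet control the number of bubbles.

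\begin{lemma}\label{L7}
We have $\int_{\partial\Omega}|\nabla u_j|^p\le C$. Consequently, if rescalings \eqref{scale} with $y_j\in\partial\Omega$ and $\rho_j\to0$ are uniformly bounded on bounded sets, then they converge to $0$ uniformly on bounded sets.
\end{lemma}

\begin{proof}
We drop the index $j$. For $z\in\Sigma$, let $B^z$ be the ball of radius $c_0d(z)/4$ about $z$. The doubled balls are disjoint by Lemma \ref{L6}. Let $\Psi$ be the map that sends $B^z$ to $z$, is the identity outside the doubled balls, and interpolates linearly along radii. Its Lipschitz constant is at most $2$. Take a fixed smooth vector field $Y_0$ equal to $\nu$ on $\partial\Omega$, and put $Y=Y_0\circ\Psi$. Since $\dv T=0$ and $DY=0$ on each $B^z$,
\begin{equation}\label{Rel}
\frac{p-1}{p}\int_{\partial\Omega}|\nabla u|^p=\int_\Omega T:DY\,dx\le C\int_{\Omega'}|T|\,dx,\qquad\Omega'=\Omega\setminus\bigcup_zB^z.
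\end{equation}

Let $x\in\Omega'$ and $d=d(x)$. Then $\dist(x,\Sigma)\ge c_0d/8$. Let $B$ be the ball of radius $c_0d/32$ about $x$, and put $t=\inf_Bu/d$. By \eqref{sel1}, $u^{q-p}\le Cd^{-p}$ on the double of $B$. So \eqref{Har} and the gradient estimate give
\[
|T(x)|\le C\,(t^p+1).
\]
Let $\pi(x)$ be a boundary point nearest to $x$. In the annulus $B_d(x)\setminus B$, the function
\[
\psi(y)=c\,t\,d\,\big((|y-x|/d)^{-\beta-1}-1\big)
\]
satisfies $\Delta_p\psi\ge c'\,t^{p-1}/d$, and $\psi\le u$ on the boundary of the annulus if $c$ is small. Since $\Delta_pu\le\mu$, either $t\le C$, or $u\ge\psi$ and hence $t\le C|\nabla u(\pi(x))|$. Therefore
\[
|T(x)|\le C\big(|\nabla u(\pi(x))|^p+1\big)\quad\text{in }\Omega'.
\]
Use this where $d<\tau$. Where $d\ge\tau$, \eqref{sel1} gives $t\le C_\tau$. The right side of \eqref{Rel} is then at most $C\tau\int_{\partial\Omega}|\nabla u|^p+C_\tau$, and a small $\tau$ gives the estimate.

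For the rescalings $v_j$, the boundary integral of $|\nabla v_j|^p$ is at most $C\rho_j^{p(\alpha_j+1)-N+1}\le C\rho_j$. Any limit of $v_j$ is thus a nonnegative $p$-superharmonic function in a half-space that vanishes on the boundary together with its gradient. It is zero by the Hopf lemma.
\end{proof}

With these lemmas in hand we can prove the first two theorems.

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\rho_j$ be the least of $1$ and the numbers $d(z)$, $z\in\Sigma_j$. First we show that
\begin{equation}\label{collar}
w_j\le C/\rho_j\quad\text{in }\{d\le\rho_j/4\}.
\end{equation}
Let $x_j$ maximize $(\rho_j/2-d)\,w_j$, and suppose that the maximum value $2R_j$ tends to infinity. Then $w_j(x_j)\to\infty$, and $w_j\le2w_j(x_j)$ within distance $R_j/w_j(x_j)$ of $x_j$. Moreover, $w_j(x_j)\,d(x_j)\le L$ by \eqref{sel1}. Rescaling about a boundary point nearest to $x_j$ with $\rho=1/w_j(x_j)$ contradicts Lemma \ref{L7}. This proves \eqref{collar}.

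Next we show that $\rho_j$ is bounded away from $0$. Otherwise, take $z_j\in\Sigma_j$ with $d(z_j)=\rho_j\to0$, rescale about its nearest boundary point with $\rho=\rho_j$, and rotate so that $z_j$ becomes $e_N$. By Lemma \ref{L6}, Lemma \ref{L5} applies with $D=\R^N_+$ and $\lambda=0$, and $\Sigma$ is as in Lemma \ref{L3}. In case (i), $v_j$ is bounded up to the boundary by \eqref{collar}, while $v_j(e_N)\ge L^{\alpha_j}$ by \eqref{sel2}. This contradicts Lemma \ref{L7}. In case (ii), \eqref{collar} and the Carleson estimate show that $v_j/m_j$ converges up to the boundary. The limit vanishes there, and by Lemma \ref{L4} every pole has nonpositive mass and $\nabla H=0$. This contradicts Lemma \ref{L3}.

It follows that $u_j$ is bounded in a fixed neighborhood of $\partial\Omega$. By Lemma \ref{L6}, the points of $\Sigma_j$ are uniformly separated, so their number is bounded. Apply Lemma \ref{L5} with $D=\Omega$ and no rescaling. Since $\|u_j\|_\infty\to\infty$, case (ii) holds, and the convergence extends to $\partial\Omega$ by the Carleson estimate.

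By Lemma \ref{L4}(ii), the normalization at $z_i$ is $(1+o(1))\,AM_{ij}^{-1/(p-1)}$. Parts (ii) and (iii) of the theorem and the pointwise bound in (i) now follow from Lemma \ref{L4}. The pointwise bound gives $\int_\Omega u_j^p\to0$ and, by dominated convergence, $\int_\Omega u_j^{q_j}\to kS^{N/p}$. Testing the equation with $u_j$ completes the proof of (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
If the theorem fails, then for each $j$ there is a solution $u_j$ with admissible parameters and $\eps_j\le1/j$ that violates one of the estimates with $C=j$. Necessarily $\|u_j\|_\infty\to\infty$. But Theorem \ref{T2} gives all of the estimates, with a fixed constant, along a subsequence.
\end{proof}

\section{Proof of Theorem \ref{T3}}

In this section $p>2$ and $\beta<p-1$. The latter is equivalent to $N<p^2-p+1$, and also to $\beta p+1<N$. For $y\in\R^N$ and $H\in D^{1,p}(\R^N)$, let
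\[
\D_y(H)=\int_{\R^N}\Big(|\nabla\Gamma_y+\nabla H|^p-|\nabla\Gamma_y|^p-p\,|\nabla\Gamma_y|^{p-2}\nabla\Gamma_y\cdot\nabla H\Big)\,dx.
\]
The integrand is nonnegative and, since $p>2$,
\begin{equation}\label{coer}
\D_y(H)\ge c\int_{\R^N}\big(|\nabla H|^p+|\nabla\Gamma_y|^{p-2}|\nabla H|^2\big)\,dx.
\end{equation}
First we express the mass as a renormalized energy.

\begin{lemma}\label{L8}
If $G=\Gamma_y+H$ is a Green function in $\Omega$, extended by zero, then $H\in D^{1,p}(\R^N)$ and
\[
-(p-1)\,\kappa H(y)=\D_y(H)-\lambda\int_\Omega G^p\,dx.
\]
\end{lemma}

\begin{proof}
The flux of $-|\nabla G|^{p-2}\nabla G$ out of $B_r(y)$ is $\kappa+O(r^p)$. Integrating by parts over $\R^N\setminus B_r(y)$ and using Lemma \ref{L1} and $\beta<p$, we get
\begin{gather*}
\int\big(|\nabla G|^p-\lambda G^p\big)=\kappa r^{-\beta}+\kappa H(y)+o(1),\qquad\int|\nabla\Gamma_y|^p=\kappa r^{-\beta},\\
\int|\nabla\Gamma_y|^{p-2}\nabla\Gamma_y\cdot\nabla H=\kappa H(y)+o(1).
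\end{gather*}
Combine these and let $r\to0$. The integrability of $|\nabla H|^p$ follows from the pointwise inequality behind \eqref{coer}.
\end{proof}

Next we construct a counterexample with a potential in place of $-\lambda$.

\begin{lemma}\label{L9}
There are $R>0$ and a finite linear combination $V$ of characteristic functions of boxes in $B_R$ with the following properties:
\begin{enumerate}
\item $\int(|\nabla v|^p+V|v|^p)<S\,\|v\|_{p^*}^p$ for some Lipschitz $v\in W^{1,p}_0(B_R)$;
\item $\D_y(H)+\int V\,|\Gamma_y+H|^p>0$ whenever $y\in\overline B_R$, $H\in D^{1,p}(\R^N)$, and $H=-\Gamma_y$ outside $B_R$;
\item $\int(|\nabla\phi|^p+V|\phi|^p)>0$ for all nonzero $\phi\in W^{1,p}_0(B_R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We will choose small numbers $\vartheta,\tau,K\in(0,1)$ and a large integer $n$, in this order. Constants $c,C$ depend only on $N$ and $p$. Put
\[
\rho=K^p,\qquad Q=(0,\rho)^N,\qquad R^{-\beta}=K^{p+\beta}\rho^N.
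\]
Let $\omega$ be the odd $1$-periodic triangle wave with $\omega(t)=t$ on $[-1/4,1/4]$ and $\omega(t)=1/2-t$ on $[1/4,3/4]$. Set
\[
b(x)=K^{p-1}\,\omega(nx_1/\rho)\,1_Q(x),\qquad V=\partial_1b+\tau K^p\,1_Q.
\]
Then $V$ has the required form, $|b|\le K^{p-1}$, and $b\to0$ weakly$^*$ in $L^\infty$ as $n\to\infty$.

(i) Let $\omega_1$ be a periodic primitive of $\omega$, fix a nonzero $\chi\ge0$ in $C_0^\infty((0,1)^N)$, and put
\[
v=\big(U-U(Re_1)\big)_++\varphi,\qquad\varphi(x)=\frac{\vartheta K\rho}{n}\,\chi(x/\rho)\,\omega_1(nx_1/\rho).
\]
On $Q$ we have $|\nabla U|\le CK^{p/(p-1)}$ and $|\nabla\varphi|\le C\vartheta K$, so
\[
\int|\nabla v|^p\le S^{N/p}+C\big(\vartheta^p+K^{p/(p-1)}\big)K^p\rho^N.
\]
As $n\to\infty$, $\varphi\to0$ and $\partial_1\varphi-\vartheta K\chi(x/\rho)\,\omega(nx_1/\rho)\to0$ uniformly. Also $1/2\le v\le2$ on $Q$ for small $K$. Hence
\[
\int V|v|^p=-p\int_Qb\,v^{p-1}\partial_1v+\tau K^p\int_Qv^p\le(-c\vartheta+C\tau)\,K^p\rho^N+o(1).
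\]
By convexity, $(U-t)_+^{p^*}\ge U^{p^*}-p^*tU^{p^*-1}$, which gives
\[
S\,\|v\|_{p^*}^p\ge S^{N/p}-CR^{-\beta}-o(1)=S^{N/p}-CK^\beta K^p\rho^N-o(1).
\]
Fix $\vartheta$ and then $\tau$ so that $C\vartheta^p+C\tau<c\vartheta/2$. Then (i) holds for small $K$ and large $n$.

(ii) Write $G=\Gamma_y+H$ and $\D=\D_y(H)$, which we may assume finite. Outside $B_R$ the integrand of $\D$ is $(p-1)|\nabla\Gamma_y|^p$, so
\begin{equation}\label{Dlow}
\D\ge cR^{-\beta}.
\end{equation}
The functions $\Gamma_y^{p-1}|\nabla\Gamma_y|$ and $|H|^{p-1}|\nabla\Gamma_y|$ lie in $L^s(Q)$ for some $s>1$. For the first this holds because $\beta p+1<N$. For the second it follows from the H\"older inequality, since $(p-1)/p^*+(\beta+1)/N<1$. Thus $|G|^p\in W^{1,1}(Q)$. Integrating by parts and using $|G|^p\ge2^{1-p}\Gamma_y^p-|H|^p$, we get
\[
\int V|G|^p\ge-I_1-I_2-I_3+2^{1-p}\tau K^p\int_Q\Gamma_y^p,
\]
where
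\begin{gather*}
I_1=CK^{p-1}\int_Q\big(|H|^{p-1}|\nabla H|+|H|^p\big),\qquad I_2=CK^{p-1}\int_Q\Gamma_y^{p-1}|\nabla H|,\\
I_3=p\,\Big|\int_Qb\,|G|^{p-2}G\,\partial_1\Gamma_y\Big|.
\end{gather*}
By \eqref{coer} and the Sobolev inequality, $I_1\le CK^{p-1}\D$.

For $I_2$, apply Young's inequality pointwise with whichever of the two terms in \eqref{coer} is better. Since $|\nabla\Gamma_y|=\beta\,\Gamma_y/|x-y|$, this gives
\[
I_2\le\frac\D4+CK^p\int_Q\Gamma_y^p\,\min\{1,K|x-y|\}^{p-2}\,dx.
\]
As $p>2$, there is $c_\tau>0$ such that the part of the last term where $K|x-y|\le c_\tau$ is at most $2^{1-p}\tau K^p\int_Q\Gamma_y^p$. The remaining part is at most
\[
C_\tau K^{p+\beta p}\rho^N=C_\tau K^{N-p}R^{-\beta}\le C_\tau K^{N-p}\,\D
\]
by \eqref{Dlow}. So for small $K$, which we now fix, $\int V|G|^p\ge-\D/2-I_3$.

The functions $|G|^{p-2}G\,\partial_1\Gamma_y/(1+\|\nabla H\|_p)^{p-1}$, for all $y$ and $H$ in question, are bounded in $L^s(Q)$. By the Rellich theorem, every sequence of them has an a.e.\ convergent subsequence, so they form a relatively compact subset of $L^1(Q)$. By the weak$^*$ convergence of $b$, \eqref{coer} and \eqref{Dlow},
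\[
I_3\le o(1)\,(1+\|\nabla H\|_p)^{p-1}\le o(1)\,\D\quad\text{as }n\to\infty,
\]
uniformly in $y$ and $H$. This proves (ii).

(iii) We have $\int V|\phi|^p\ge-pK^{p-1}\int_Q|\phi|^{p-1}|\nabla\phi|\ge-CK^{p-1}\int|\nabla\phi|^p$, and $K$ is small.
\end{proof}

It remains to replace the potential by holes.

\begin{proof}[Proof of Theorem \ref{T3}]
Let $\bar\lambda=1+\|V\|_\infty$ and $W=V+\bar\lambda$. Up to a null set, $B_R$ is a finite union of open pieces on each of which $W$ is a positive constant. Consider the cubes of side $1/k$ centered at the points of $k^{-1}\mathbb Z^N$. From each cube contained in one piece, remove the concentric closed ball whose radius $r$ is given by $\kappa r^{N-p}=Wk^{-N}$. For large $k$, what is left of $B_R$ is a smooth bounded domain $\Omega_k$.

We use two standard facts about this perforation (see \cite{CM} and, for $1<p<N$, Ansini and Braides \cite{AnB}, applied in each piece). First, if $O\subset B_R$ is open, $\phi_k\rightharpoonup\phi$ in $W^{1,p}(O)$, and $\phi_k$ vanishes on the holes, then
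\begin{equation}\label{liminf}
\liminf\int_O|\nabla\phi_k|^p\ge\int_O\big(|\nabla\phi|^p+W|\phi|^p\big).
\end{equation}
Second, for Lipschitz $v\in W_0^{1,p}(B_R)$ there are $v_k\in W^{1,p}_0(\Omega_k)$ with $v_k\to v$ in $L^{p^*}$ and $\int|\nabla v_k|^p\to\int(|\nabla v|^p+W|v|^p)$. They are obtained by multiplying $v$, around each hole, by the radial $p$-harmonic function that rises from $0$ on the hole to $1$ at radius $1/(2k)$. The second fact and Lemma \ref{L9}(i) show that $S_{\bar\lambda}<S$ in $\Omega_k$ for large $k$.

We claim that for large $k$, every Green function in $\Omega_k$ with $0\le\lambda\le\bar\lambda$ has negative mass. Otherwise Lemma \ref{L8} gives Green functions $G_k=\Gamma_{y_k}+H_k$ along a subsequence, with $y_k\to y\in\overline B_R$ and
\begin{equation}\label{bad}
\D_{y_k}(H_k)\le\bar\lambda\int_{B_R}G_k^p.
\end{equation}
Let $t_k=\|\nabla H_k\|_p$. Note that $\Gamma_{y_k}\to\Gamma_y$ in $L^p(B_R)$ and smoothly away from $y$.

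Suppose $t_k$ is bounded. Then $H_k\rightharpoonup H$ in $D^{1,p}(\R^N)$, with $H=-\Gamma_y$ outside $B_R$, and $G_k\to G=\Gamma_y+H$ in $L^p(B_R)$. In the integral defining $\D_{y_k}(H_k)$, discard $B_r(y)$, apply \eqref{liminf} to $G_k$ on $B_R\setminus\overline{B_r(y)}$, and use Fatou's lemma outside $B_R$. Letting $r\to0$, we obtain from \eqref{bad}
\[
\D_y(H)+\int_{B_R}W|G|^p\le\bar\lambda\int_{B_R}|G|^p,
\]
contrary to Lemma \ref{L9}(ii).

Suppose $t_k\to\infty$. Then $H_k/t_k$ converges weakly to some $\phi\in W^{1,p}_0(B_R)$, and $G_k/t_k\to\phi$ in $L^p(B_R)$. By \eqref{coer} and \eqref{bad}, $\phi\ne0$. Dividing \eqref{bad} by $t_k^p$ and arguing as before gives $\int(|\nabla\phi|^p+V|\phi|^p)\le0$, contrary to Lemma \ref{L9}(iii). The claim is proved.

Fix such a domain $\Omega=\Omega_k$. The function $\lambda\mapsto S_\lambda$ is concave and nonincreasing, with $S_0=S$ and $S_{\lambda_1}=0$. So $S_{\lambda_*}=S$ and $0\le\lambda_*<\min\{\bar\lambda,\lambda_1\}$. Part (i) holds for any $\lambda_0$ strictly between $\lambda_*$ and this minimum.

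For (ii), let $\lambda_j\downarrow\lambda_*$ with $\lambda_j<\lambda_0$. Since $0<S_{\lambda_j}<S$, the infimum $S_{\lambda_j}$ is attained \cite{GV}. A multiple $u_j$ of a nonnegative minimizer solves \eqref{P} with $\eps=\mu=0$, and $\int_\Omega u_j^{p^*}=S_{\lambda_j}^{N/p}\to S^{N/p}$. If $\|u_j\|_\infty$ were unbounded, Theorem \ref{T2} would apply with a single blow-up point. By \eqref{rate} it would produce a Green function of mass zero for $\lambda=\lambda_*$, contrary to (i). Hence a subsequence of $u_j$ converges in $C^1(\overline\Omega)$, and its limit, normalized in $L^{p^*}(\Omega)$, attains $S_{\lambda_*}$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AB} V. Agostiniani and S. Borghini, Estimates for the $p$-Green function near the pole, arXiv:2607.27071.
\bibitem{AE1} S. Angeloni and P. Esposito, The Green function for $p$-Laplace operators, arXiv:2203.01206.
\bibitem{AE2} S. Angeloni and P. Esposito, The quasi-linear Brezis--Nirenberg problem in low dimensions, J. Funct. Anal. 286 (2024).
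\bibitem{AnB} N. Ansini and A. Braides, Asymptotic analysis of periodically-perforated nonlinear media, J. Math. Pures Appl. 81 (2002), 439--451.
\bibitem{BLR} A. Bahri, Y. Y. Li, and O. Rey, On a variational problem with lack of compactness: the topological effect of the critical points at infinity, Calc. Var. Partial Differential Equations 3 (1995), 67--93.
\bibitem{B} H. Brezis, Elliptic equations with limiting Sobolev exponents---the impact of topology, Comm. Pure Appl. Math. 39 (1986), S17--S39.
\bibitem{BN} H. Brezis and L. Nirenberg, Positive solutions of nonlinear elliptic equations involving critical Sobolev exponents, Comm. Pure Appl. Math. 36 (1983), 437--477.
\bibitem{BP} H. Brezis and L. A. Peletier, Asymptotics for elliptic equations involving critical growth, in Partial Differential Equations and the Calculus of Variations, Vol. I, Birkh\"auser, 1989, 149--192.
\bibitem{CPY} D. Cao, S. Peng, and S. Yan, Infinitely many solutions for $p$-Laplacian equation involving critical Sobolev growth, J. Funct. Anal. 262 (2012), 2861--2902.
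\bibitem{CM} D. Cioranescu and F. Murat, A strange term coming from nowhere, in Topics in the Mathematical Modelling of Composite Materials, Birkh\"auser, 1997, 45--93.
\bibitem{DP} L. Damascelli and F. Pacella, Monotonicity and symmetry of solutions of $p$-Laplace equations, $1<p<2$, via the moving plane method, Ann. Scuola Norm. Sup. Pisa 26 (1998), 689--707.
\bibitem{DMS} M. Degiovanni, A. Musesti, and M. Squassina, On the regularity of solutions in the Pucci--Serrin identity, Calc. Var. Partial Differential Equations 18 (2003), 317--334.
\bibitem{D} O. Druet, Elliptic equations with critical Sobolev exponents in dimension 3, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 19 (2002), 125--142.
\bibitem{FMS} A. Farina, L. Montoro, and B. Sciunzi, Monotonicity and one-dimensional symmetry for solutions of $-\Delta_pu=f(u)$ in half-spaces, Calc. Var. Partial Differential Equations 43 (2012), 123--145.
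\bibitem{GP} J. Garc\'ia Azorero and I. Peral Alonso, On limits of solutions of elliptic problems with nearly critical exponent, Comm. Partial Differential Equations 17 (1992), 2113--2126.
\bibitem{GV} M. Guedda and L. V\'eron, Quasilinear elliptic equations involving critical Sobolev exponents, Nonlinear Anal. 13 (1989), 879--902.
\bibitem{Han} Z.-C. Han, Asymptotic approach to singular solutions for nonlinear elliptic equations involving critical Sobolev exponent, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 8 (1991), 159--174.
\bibitem{KV} S. Kichenassamy and L. V\'eron, Singular solutions of the $p$-Laplace equation, Math. Ann. 275 (1986), 599--615.
\bibitem{KP} M. C. Knaap and L. A. Peletier, Quasilinear elliptic equations with nearly critical growth, Comm. Partial Differential Equations 14 (1989), 1351--1383.
\bibitem{KL} T. K\"onig and P. Laurain, Fine multibubble analysis in the higher-dimensional Brezis--Nirenberg problem, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire 41 (2024).
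\bibitem{Le} P. Le, Critical anisotropic $p$-Laplace equations without finite energy: classification and a Schoen-type Harnack inequality, arXiv:2610.00337.
\bibitem{Li} Y. Y. Li, Prescribing scalar curvature on $S^n$ and related problems, Part I, J. Differential Equations 120 (1995), 319--410.
\bibitem{Lb} G. M. Lieberman, Boundary regularity for solutions of degenerate elliptic equations, Nonlinear Anal. 12 (1988), 1203--1219.
\bibitem{PSS} K. Perera, R. Shivaji, and I. Sim, A class of semipositone $p$-Laplacian problems with a critical growth reaction term, arXiv:1612.08921.
\bibitem{QZ} G. Qin and Y. R.-Y. Zhang, A Pohozaev-type neck proof of a conditional Harnack inequality in the critical $p$-Laplacian setting, arXiv:2606.05990.
\bibitem{Rey} O. Rey, Proof of two conjectures of H. Brezis and L. A. Peletier, Manuscripta Math. 65 (1989), 19--37.
\bibitem{Sc} B. Sciunzi, Classification of positive $\mathcal D^{1,p}(\R^N)$-solutions to the critical $p$-Laplace equation in $\R^N$, Adv. Math. 291 (2016), 12--23.
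\bibitem{Tr} N. S. Trudinger, On Harnack type inequalities and their application to quasilinear elliptic equations, Comm. Pure Appl. Math. 20 (1967), 721--747.
\bibitem{Va} J. L. V\'azquez, A strong maximum principle for some quasilinear elliptic equations, Appl. Math. Optim. 12 (1984), 191--202.
\bibitem{Ve} J. V\'etois, A priori estimates and application to the symmetry of solutions for critical $p$-Laplace equations, J. Differential Equations 260 (2016), 149--161.
\bibitem{Z} Y. R.-Y. Zhang, Critical $p$-Laplace equations with monotone coefficients: Liouville classification and a Schoen-type Harnack inequality, arXiv:2608.09113.
\end{thebibliography}

\end{document}
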